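\documentclass[aps,prl,onecolumn,longbibliography,a4paper]{revtex4-1}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\kB}{k_{\rm B}}

\begin{document}

\title{Exact exponents for bidirectional transport in the kinetic theory of an isolated Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\textbf{
Isolated many-body systems far from equilibrium can lose the memory of their preparation long before they thermalise, and then evolve according to universal power laws~\cite{Micha,Berges,Pruefer,Erne}.
In a quench-cooled Bose gas this evolution runs in two directions, with atoms collecting in the infrared (IR) while their energy moves to the ultraviolet (UV)~\cite{Svistunov,Glidden}.
The exponents are usually fitted over a limited time, or deduced by assuming both self-similarity and a dominant collision process, and different assumptions give different answers.
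Here we derive the scaling laws from the isotropic quantum Boltzmann equation with neither assumption.
We prove, with matching upper and lower bounds, that after a deep quench the energy-carrying momentum grows as $t^{1/4}$ and the non-condensed fraction decays as $t^{-1/2}$, until both saturate at the scale of their thermal values.
This holds for every initial distribution with a finite fourth moment of the momentum, and the wait for condensation is at most logarithmic in the initial degeneracy.
Within kinetic theory the asymptotic UV exponents are therefore $\alpha=-5/4$ and $\beta=-1/4$ at every interaction strength, and the four-wave value $\beta=-1/6$ can only be transient.
}

\medskip

Dynamic scaling of a momentum distribution $n_k$ means that
\begin{equation}
n_k(k,t)=(t/t_0)^{\alpha}\,n_k\big((t/t_0)^{\beta}k,\,t_0\big)
\label{eq:scaling}
\end{equation}
in some range of $k$. Glidden {\it et al.}~\cite{Glidden} observed this at both ends of the spectrum of a homogeneous 3D gas, over a factor of eight in time. In the UV they found $\alpha=-0.67(6)$ and $\beta=-0.14(2)$, near the value $\beta=-1/6$ of four-wave turbulence~\cite{Dyachenko,Zhu}. Later experiments studied the 2D gas~\cite{Gazo} and, in 3D, separated the IR dynamics into a kinetic stage~\cite{Fischer} and a subsequent coarsening~\cite{Martirosyan}. For the UV there is also a competing prediction. If the dominant collisions involve a condensed atom, power counting gives $\beta=-1/4$~\cite{Chatrchyan,EVmemoir,KV}.

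Rigorous work has established much of the qualitative picture. For the classical-wave kinetic equation, Escobedo and Vel\'azquez~\cite{EVmemoir} proved that energy escapes to the UV (see also Ref.~\cite{ST}), and obtained an upper estimate on the rate, which they describe as optimal. They conjectured that the escape is self-similar and governed by a reduced three-wave equation, for which Kierkels and Vel\'azquez~\cite{KV} constructed particular solutions with $\beta=-1/4$. For the quantum equation, condensation in finite time is known~\cite{Lu13,EVinv,LuoLiu}. So is eventual relaxation to equilibrium, with a proven power just below $1/152$ and a prefactor that depends on the density and energy~\cite{CaiLu}. For related wave equations with an inert condensate, the non-condensed fraction has a proven decay power below $1/40$~\cite{LuoLiu2}. To our knowledge, it has not been shown that a general solution attains the predicted rate of transport in either direction.

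We consider a homogeneous, isotropic gas of density $\rho$, atom mass $m$, and scattering length $a$. The occupations $f_i=f(\varepsilon_i,t)\propto n_k$ obey
\begin{equation}
\partial_t f_1=\frac{8ma^2}{\pi\hbar^3}\iint\dd\varepsilon_3\,\dd\varepsilon_4\,
\frac{\min_i\sqrt{\varepsilon_i}}{\sqrt{\varepsilon_1}}
\big[f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4)\big],
\label{eq:BN}
\end{equation}
with $\varepsilon_2=\varepsilon_3+\varepsilon_4-\varepsilon_1\ge0$. We use the standard weak form of this equation~\cite{Lu04,EVmemoir}, in which a condensate can form and continues to take part in collisions (see Methods). Writing the conserved energy per atom as $\varepsilon_0=\hbar^2k_0^2/(2m)$, we define
\begin{equation}
x=\frac{\varepsilon}{\varepsilon_0},\qquad
\tau=\frac{mk_0^2}{32\pi^3\hbar\rho^2a^2},\qquad
q=\frac{k_0^3}{4\pi^2\rho},
\end{equation}
and from now on measure time in units of $\tau$. This removes $a$ from the problem. The only remaining parameter is the inverse degeneracy $q$, which is small for a deep quench; $q=0$ is the classical-wave equation. The equilibrium thermal fraction is $\approx1.64\,q^{2/5}$, and $\kB T_{\rm eq}\propto q^{-2/5}\varepsilon_0$.

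Let $F_t$ be the probability distribution of $x$, and $\av{\cdot}$ the corresponding average, so that $\av{1}=\av{x}=1$. We follow the two directions of transport through
\begin{equation}
\nu(t)=1-F_t(\{0\}),\qquad M(t)=\av{x^2}=(k_{\rm UV}/k_0)^2 .
\end{equation}
Here $\nu$ is the non-condensed fraction, and $k_{\rm UV}$ is the root-mean-square momentum weighted by the spectral energy density. The initial state enters only through $M_0=M(0)$ and its low-energy population:
\begin{equation}
\kappa=\inf_{0<r\le1}\frac{F_0([0,r])}{r^{3/2}},\qquad
\ell=1+\ln\frac{2}{\kappa+q}.
\end{equation}
If the modes below $k_0$ are all comparably filled, $\ell$ is of order one, and for any state $\ell\le1+\ln(2/q)$. Finally, we set
\begin{equation}
t_*=q^{-4/5},\qquad L(t)=\sqrt{\min(t,t_*)},
\end{equation}
with $t_*=\infty$ for $q=0$. Throughout, $q_0$, $c$, and $C$ are positive numerical constants, independent of $q$ and of the solution. The last two may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$.

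\medskip
\noindent\textbf{Theorem 1.} {\it Let $0\le q\le q_0$, $\kappa+q>0$, and $M_0<\infty$. Every solution satisfies, for all $t\ge C\ell$,
\begin{equation}
\frac{1}{M_0+CL(t)}\;\le\;\frac1{M(t)}\;\le\;\nu(t)\;\le\;\frac{C}{L(t)} .
\label{eq:main}
\end{equation}
Moreover, with $L=L(t)$ and for every $r>0$,}
\begin{equation}
\frac1{L^2}\int_t^{t+L^2}F_{t'}\big((0,r]\big)^2\,\dd t'\le \frac{Cr}{L^3}.
\label{eq:RJ}
\end{equation}

The two ends of Eq.~\eqref{eq:main} match once $L\ge M_0$. In the scaling window $\max(C\ell,M_0^2)\le t\le t_*$, we thus have
\begin{equation}
\nu\asymp t^{-1/2},\qquad k_{\rm UV}\asymp k_0\,t^{1/4},\qquad
\av{x^p}\asymp t^{(p-1)/2}\quad(0<p\le2),
\label{eq:laws}
\end{equation}
with constants that retain no memory of the initial state. At fixed $M_0$, the window covers arbitrarily many decades as $q\to0$. After it ends, $\nu\asymp q^{2/5}$ and $M\asymp q^{-2/5}$ stay within constant factors of their equilibrium values. The logarithmic wait cannot be shortened in general: if all atoms start with the same energy, it takes a time $\asymp\ln(1/q)$ for half of them to condense.

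The moments in Eq.~\eqref{eq:laws} are those of Eq.~\eqref{eq:scaling} with $\alpha=-5/4$ and $\beta=-1/4$, and no other exponents can persist. Suppose that Eq.~\eqref{eq:scaling} holds for two times $t_0<t$ in the window, on a momentum range that carries at least half of the energy at each of them. Then (see Methods)
\begin{equation}
\left|\alpha+\tfrac54\right|+\left|\beta+\tfrac14\right|\le\frac{C}{\ln(t/t_0)} .
\label{eq:exponents}
\end{equation}
The slower law $\beta=-1/6$ is excluded by the {\it lower} bound on $M$. For $q=0$, our upper bound on $M$ goes in the same direction as the estimate of Ref.~\cite{EVmemoir}, and we do not claim that direction as new.

Theorem 1 also accounts for the opposite drifts of the two apparent temperatures introduced in Ref.~\cite{Glidden}. The temperature inferred from the energy-carrying momentum rises as $T_{\rm eq}(t/t_*)^{1/2}$. The one inferred from low momenta is defined by $f=\kB T_{\rm low}/\varepsilon$, or $F((0,r])=2q\sqrt r\,\kB T_{\rm low}/\varepsilon_0$. By Eq.~\eqref{eq:RJ}, its root-mean-square time average is at most $CT_{\rm eq}(t_*/t)^{3/4}$.

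Both flows are controlled by one mechanism. Atoms in an energy shell $[r,2r)$ amplify the population below $r$, at a rate at least proportional to the square of their number. The population below $r$ cannot exceed the total, so no shell can remain well populated for long. At small $r$ this produces the condensate, and at large $r$ it pushes the energy outwards. Luo and Liu~\cite{LuoLiu} used an amplification inequality of this type, on small dyadic shells, to prove finite-time condensation. The version we derive has no logarithmic loss, holds on all scales, and has an error term controlled by $\nu$ itself. These features allow us to iterate it and obtain sharp exponents.

We next ask how much the UV law depends on the IR, where Eq.~\eqref{eq:BN} fails for kinetic energies below the interaction energy. We keep the two conservation laws, but require the kinetic equation only for observables $\av{\varphi}$ with $\varphi$ affine on $[0,1/8]$. Atoms with $x<1/8$ then still act as collision partners, but may be redistributed among themselves in any way that conserves their number and energy.

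\medskip
\noindent\textbf{Theorem 2.} {\it Under these weaker assumptions, let $0\le q\le q_0$, $M_0<\infty$, and suppose that $\ell'=1+\ln\{2/[F_0([0,1/8])+q]\}$ is finite. Then}
\begin{equation}
c\sqrt t\le M(t)\le M_0+C\sqrt t\qquad\text{\it for }\ C\ell'\le t\le t_* .
\end{equation}

The law $k_{\rm UV}\asymp k_0t^{1/4}$ therefore does not require a true condensate. For $q=0$, after a shift of the time origin, Theorem 2 covers every solution with $M_0<\infty$ whose atoms accumulate towards $x=0$. This includes pulsating solutions~\cite{EVmemoir}, which never condense.

Finally, we show that the dynamics in the window obey a closed equation with no parameters. For a scale $\lambda>0$ and a set $A\subset(0,\infty)$, define the rescaled distribution $G_s(A)=\lambda F_{\lambda^2s}(\lambda A)$, which has unit energy.

\medskip
\noindent\textbf{Theorem 3.} {\it In the setting of Theorem 1, let $\psi$ be a compactly supported $C^2$ function on $[0,\infty)$ with $\psi(0)=0$. For $C\ell\le\lambda^2s\le t_*$,
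\begin{equation}
\frac{\dd}{\dd s}\int\psi\,\dd G_s=
\iint\frac{\psi(y+z)+\psi(|y-z|)-2\psi(\max(y,z))}{\sqrt{yz}}\,\dd G_s(y)\,\dd G_s(z)+\mathcal R,
\label{eq:three}
\end{equation}
where $|\mathcal R|\le C\big(\|\psi'\|_\infty\,\lambda^{-1}s^{-3/2}+\|\psi\|_\infty\,q\lambda^{5/2}s^{-1/4}\big)$.}
\medskip

The remainder is small for $1\ll\lambda\ll\sqrt{t_*}$. Without it, and up to the unit of time, Eq.~\eqref{eq:three} is the three-wave equation obtained heuristically in Refs.~\cite{EVmemoir,KV}. Theorem 3 justifies that reduction, with an error bound that also covers the quantum terms.

In summary, the kinetic equation alone fixes the exponents of bidirectional transport and the window in which they apply. Our results have three limitations. First, we have not proved that $G_s$ collapses onto a unique profile, so that part of the conjecture of Ref.~\cite{EVmemoir} remains open. Second, our IR law concerns the number of condensed atoms. The narrowing of the quasi-condensate measured in Ref.~\cite{Glidden}, and the timescales $\propto1/a$ found there, lie outside Eq.~\eqref{eq:BN}. Third, our constants are large and not optimised, so the bounds are asymptotic statements about deep quenches. The $40\%$ equilibrium condensed fraction in Ref.~\cite{Glidden} corresponds to $q\approx0.08$ and $t_*\approx7$, which suggests, but does not prove, that the measured $\beta$ is a crossover value. A condensed fraction of $95\%$ would give $t_*\approx10^3$. Such a quench, in the weakly interacting regime where $\tau\propto(\rho a)^{-2}$ has now been observed~\cite{Fischer}, would be a natural test of Eq.~\eqref{eq:laws}.

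\setcounter{equation}{0}
\renewcommand\theequation{S\arabic{equation}}

\section{Methods}

\textbf{Weak form.}
Multiply Eq.~\eqref{eq:BN} by $\sqrt{\varepsilon_1}\,\varphi_1$, integrate, and use the symmetries $1\leftrightarrow2$ and $(12)\leftrightarrow(34)$. The integrand becomes $\min_i\sqrt{\varepsilon_i}\,f_3f_4(f_1+\frac12)(\varphi_1+\varphi_2-\varphi_3-\varphi_4)$. With $\dd F=qf\sqrt x\,\dd x$, and after symmetrising the cubic term as in Refs.~\cite{Lu13,EVinv}, this gives
\begin{equation}
\frac{\dd}{\dd t}\av{\varphi}=\iiint K[\varphi]\,\dd F\,\dd F\,\dd F+q\iint J[\varphi]\,\dd F\,\dd F .
\label{eq:weak}
\end{equation}
The kernels are symmetric. For ordered arguments $u\le v\le w$ and $y\le z$ they are
\begin{align}
K[\varphi]&=\frac{1}{3\sqrt{vw}}\Big\{\big[\varphi(w+v-u)+\varphi(w-v+u)-2\varphi(w)\big]
+\theta\big[\varphi(w)+\varphi(u+v-w)-\varphi(u)-\varphi(v)\big]\Big\},
\label{eq:K}\\
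J[\varphi]&=\frac1{2\sqrt z}\int_0^{y+z}\min\Big(1,\sqrt{\tfrac xy},\sqrt{\tfrac{y+z-x}{y}}\Big)\,\Delta\,\dd x,\qquad
\Delta=\varphi(x)+\varphi(y+z-x)-\varphi(y)-\varphi(z).
\label{eq:J}
\end{align}
Here $\theta=\sqrt{(u+v-w)/u}\le1$ if $w<u+v$; otherwise the $\theta$ term is absent. Also, $K=0$ if $v=0$, $J=0$ if $z=0$, and the minimum in $J$ equals 1 if $y=0$.

A {\it solution} is a weakly continuous family of probability measures $F_t$ on $[0,\infty)$, with $\av x=1$, that satisfies the time integral of Eq.~\eqref{eq:weak} for all test functions. These are the $\varphi$ for which $\varphi'$ is Lipschitz and $\varphi''$ has compact support. Global solutions exist for every $F_0$ if $q>0$~\cite{Lu04,CaiLu}, and for sufficiently decaying $F_0$ if $q=0$~\cite{EVmemoir}. We do not need uniqueness. Time derivatives are understood almost everywhere.

For convex $\varphi$, both square brackets in Eq.~\eqref{eq:K} are nonnegative. If $0\le\varphi''\le2$, the first is at most $2(v-u)^2$. The second, when present, is at most $2(w-u)(w-v)\le2uv$. Since $(v-u)^2+uv\le v^2$,
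\begin{equation}
0\le K[\varphi]\le\tfrac23\,v^{3/2}w^{-1/2}.
\label{eq:Kbound}
\end{equation}
For convex $\varphi$ we also split $J=J^++J^-$. The part $J^-\le0$ comes from $x\in[y,z]$, where $\Delta\le0$ and the minimum in Eq.~\eqref{eq:J} equals 1. The part $J^+\ge0$ comes from $x<y$ and its mirror image $x>z$, which have total length $2y$. If $0\le\varphi''\le2$, then $\Delta\le2yz$ there, so
\begin{equation}
J^+[\varphi]\le2y^2\sqrt z,\qquad \iint J^+[\varphi]\,\dd F\,\dd F\le4\av{x^{3/2}}\le4\sqrt M .
\label{eq:Jbound}
\end{equation}
We take $q_0\le1$, so that $qt_*^{5/4}=1$ and $qt_*\le1$ for $q>0$. We repeatedly use $F([R,\infty))\le1/R$. For a time interval $I$ of length $|I|$ we write $\|g\|_I=(\int_Ig^2\,\dd t)^{1/2}$. A number is called dyadic if it is an integer power of 2.

\vspace{3mm}
\textbf{Amplification inequality.}
Define the convex, nonincreasing function
\begin{equation*}
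\chi(s)=1-\tfrac43s\quad(s\le\tfrac12),\qquad \chi(s)=\tfrac43(1-s)^2\quad(\tfrac12\le s\le1),\qquad\chi(s)=0\quad(s\ge1).
\end{equation*}
For $r>0$ let
\begin{equation*}
P_r=\av{\chi(x/r)},\qquad S_r=F([r,2r)),\qquad \sigma_r=\int_{x>r/2}\sqrt x\,\dd F\le\min\big(\sqrt\nu,\sqrt{2/r}\big).
\end{equation*}
We claim that
\begin{equation}
\dot P_r\ge P_r\Big(\frac{S_r^2}{96\,r}-q\sigma_r\Big).
\label{eq:amp}
\end{equation}

Put $\varphi=\chi(\cdot/r)$. Since $K\ge0$, we may keep only the triples in which $u<r$ and $v,w$ lie in the same quarter of $[r,2r)$. Then $\delta=w-v\le r/4$, and the braces in Eq.~\eqref{eq:K} equal
\begin{equation*}
\varphi(u+\delta)+\theta[\varphi(u-\delta)-\varphi(u)].
\end{equation*}
If $u\le r/2$, this is at least $\chi(3/4)=1/12$. If $u>r/2$, then $\theta\ge1/\sqrt2$, and by convexity it is at least $\theta[\varphi(u+\delta)+\varphi(u-\delta)-\varphi(u)]\ge\theta\varphi(u)$. In both cases $K\ge\varphi(u)/(72r)$. Any of the three integration variables can be $u$, and the squared populations of the four quarters add up to at least $S_r^2/4$. This gives the first term in Eq.~\eqref{eq:amp}.

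For the second term, consider $x\in[y,z]$. If $z\le r/2$, then $\varphi$ is affine on $[y,z]$ and $\Delta=0$. Otherwise $\Delta\ge-\varphi(y)$, because $\varphi(x)\ge\varphi(z)$ and $\varphi\ge0$. Thus $J\ge-\frac12\sqrt z\,\varphi(y)\mathbf 1_{z>r/2}$, whose integral over both orderings is at least $-P_r\sigma_r$. This proves Eq.~\eqref{eq:amp}.

Now let $h_r=-\ln P_r\ge0$. If $P_r(t_1)>0$, integrating Eq.~\eqref{eq:amp} over $I=[t_1,t_2]$ gives
\begin{equation}
h_r(t_2)+\frac{\|S_r\|_I^2}{96\,r}\le h_r(t_1)+q\int_I\sigma_r\,\dd t .
\label{eq:budget}
\end{equation}
For $r\ge2$ we have $P_r\ge1-4/(3r)\ge1/3$, and so $h_r\le(1-P_r)/P_r\le4/r$. Therefore $\|S_r\|_I^2\le96(4+q|I|\sqrt{2r})$, and on any time interval
\begin{equation}
\|S_r\|_I\le C\qquad\text{if }\ |I|\le t_*\ \text{ and }\ 2\le r\le\sqrt{|I|}.
\label{eq:shell}
\end{equation}

\vspace{3mm}
\textbf{Onset of condensation.}
We first show that spontaneous collisions provide a seed for the amplification. Let $r\le1$ and $\varphi=\chi(\cdot/r)$. The terms $-\varphi(y)-\varphi(z)$ in $\Delta$ contribute at least $-2\sqrt z\,\varphi(y)$ to $J$, and hence at least $-4P_r$ to its integral. The other two terms are nonnegative. For $r/2\le y\le z\le2$ they contribute at least $cr^{3/2}$, from the range $x\le r/2$ on which $\varphi\ge1/3$. Since $F([r/2,2])\ge\frac12-3P_r$, we have $F([r/2,2])^2\ge\frac14-3P_r$. Dropping $K\ge0$, we obtain $\dot P_r\ge q(cr^{3/2}-CP_r)$, and so
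\begin{equation}
P_r(1)\ge c\big[F_0([0,r/2])+qr^{3/2}\big]\ge c(\kappa+q)r^{3/2}.
\label{eq:seed}
\end{equation}

Take $I$ starting at $t=1$, with $4\le|I|\le t_*$. For dyadic $r\le1$, Eqs.~\eqref{eq:budget} and \eqref{eq:seed} give $\|S_r\|_I^2\le Cr[\ell+\ln(1/r)]$, so the norms $\|S_r\|_I$ sum to at most $C\sqrt\ell$. By Eq.~\eqref{eq:shell}, the dyadic shells with $2\le r\le\sqrt{|I|}$ contribute at most $C\ln|I|$. The fraction of atoms above $\sqrt{|I|}$ is at most $|I|^{-1/2}$. Hence
\begin{equation*}
\|\nu\|_I\le C\big(\sqrt\ell+\ln|I|\big).
\end{equation*}
Choose $|I|=C_0\ell$, with the numerical constant $C_0$ so large that $\|\nu\|_I^2\le|I|/4$. This choice is allowed for small $q_0$, because $\ell\le1+\ln(2/q)$ and $t_*=q^{-4/5}$. There is then a time $s_0\le C\ell$ at which $\nu(s_0)\le1/2$.

\vspace{3mm}
\textbf{Decay of the non-condensed fraction.}
Let $H=-\ln(1-\nu)\ge\nu$, so that $H(s_0)\le1$. As $r\downarrow0$, $h_r$ increases to $H$, and Eq.~\eqref{eq:budget} gives
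\begin{equation}
H(t_2)\le H(t_1)+q\int_{t_1}^{t_2}\sqrt\nu\,\dd t .
\label{eq:H}
\end{equation}
Set $C_1=2\times10^6$ and $b_*=(2C_1q)^{2/5}$, and take $q_0$ small enough that $b_*\le1$. Suppose that $H(t_1)\le b$ for some $b>0$ with $b_*\le b\le1$, and let $I=[t_1,t_1+C_1/b^2]$. We show that
\begin{equation}
H\le2b\ \text{ throughout }I,\qquad H\le b/2\ \text{ at some time in the second half of }I.
\label{eq:halve}
\end{equation}

The condition $b\ge b_*$ means that $q|I|\le\sqrt b/2$. By Eq.~\eqref{eq:H}, $\bar H=\sup_IH$ is finite and obeys $\bar H\le b+\frac12\sqrt{b\bar H}$. This gives $\bar H\le2b$, and hence $q\int_I\sigma_r\,\dd t\le b$. Since $h_r(t_1)\le b$, Eq.~\eqref{eq:budget} yields $\|S_r\|_I^2\le192\,rb$ for every $r>0$. Summing the norms over $r=2^{-j}(8/b)$, $j\ge1$, we find
\begin{equation*}
\big\|F\big((0,8/b)\big)\big\|_I\le\frac{\sqrt{1536}}{\sqrt2-1}<100 .
\end{equation*}
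At some time in the second half of $I$ we therefore have $F((0,8/b))\le100\sqrt{2/|I|}=b/10$. Since also $F([8/b,\infty))\le b/8$, at that time $\nu\le b/4$ and $H\le\nu/(1-\nu)\le b/3$. This proves Eq.~\eqref{eq:halve}.

Starting from $s_0$, apply Eq.~\eqref{eq:halve} successively with $b_j=\max(2^{-j},b_*)$, $j\ge0$. This gives times $s_j\to\infty$ such that $H(s_j)\le b_j$, $s_{j+1}-s_j\le C_1/b_j^2$, and $H\le2b_j$ on $[s_j,s_{j+1}]$. For $t$ in that interval, either $b_j=b_*$, or $t-s_0\le C_1\sum_{i\le j}4^i\le2C_1/b_j^2$. In both cases
\begin{equation}
\nu(t)\le H(t)\le C/L(t)\qquad(t\ge2s_0),
\label{eq:nu}
\end{equation}
which is the last inequality in Eq.~\eqref{eq:main}. The middle one is the Cauchy--Schwarz inequality $1=\av x^2\le\nu M$.

For Eq.~\eqref{eq:RJ}, take $I=[t,t+L^2]$ with $L=L(t)$. By Eq.~\eqref{eq:nu}, the right-hand side of Eq.~\eqref{eq:budget} is at most $C/L+CqL^{3/2}\le C/L$. Thus $\|S_{r'}\|_I\le C\sqrt{r'/L}$ for all $r'$, and we sum over $r'=2^{-j}r$, $j\ge0$.

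\vspace{3mm}
\textbf{Upper bound on the UV scale.}
Let $\Phi(x)=\max(x-4,0)^2$ and $Y=\av\Phi$, so that $Y\le M\le Y+8$. We first check that Eq.~\eqref{eq:weak} applies to $\Phi$. For $R\ge8$, let $\Phi_R$ equal $\Phi$ on $[0,R]$ and continue along its tangent beyond $R$. For $x<y$ we have $\Delta\le y\Phi_R'(2z)\le4y\min(z,R)$. Since $\Phi_R(z)\ge z\min(z,R)/4$ for $z\ge8$,
\begin{equation*}
J^+[\Phi_R]\le4y\sqrt z\,\min(z,R)\le Cy\,[z+\Phi_R(z)].
\end{equation*}
Together with Eq.~\eqref{eq:Kbound}, this gives $\dd\av{\Phi_R}/\dd t\le C(1+\av{\Phi_R})$, uniformly in $R$. Hence $M$ is bounded on bounded time intervals. The quantities $K[\Phi_R]$, $J^+[\Phi_R]$, and $-J^-[\Phi_R]$ increase with $R$, and the integrals of the first two stay bounded by Eqs.~\eqref{eq:Kbound} and \eqref{eq:Jbound}. Monotone convergence then extends Eq.~\eqref{eq:weak} to $\Phi$.

Let $D(t)$ be the cubic term for $\Phi$. The kernel $K[\Phi]$ vanishes unless $w>2$. By Eq.~\eqref{eq:Kbound}, it is at most $2/\sqrt w$ if $v<2$, and at most $\sqrt{vw}$ if $v\ge2$. Therefore
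\begin{equation*}
D\le C(B_-+B_+^2),\qquad B_\pm=\int_{x\ge2}x^{\pm1/2}\,\dd F .
\end{equation*}
Let $1\le|I|\le t_*$. We use Eq.~\eqref{eq:shell} on the dyadic shells with $2\le r\le\sqrt{|I|}$, and $\av x=1$ for $x>\sqrt{|I|}$. This gives
\begin{equation*}
\|B_-\|_I\le C\sum_r r^{-1/2}+|I|^{-1/4}\le C,\qquad
\|B_+\|_I\le C\sum_r r^{1/2}+|I|^{1/4}\le C|I|^{1/4},
\end{equation*}
and hence
\begin{equation}
\int_ID\,\dd t\le C\sqrt{|I|}.
\label{eq:D}
\end{equation}

The quadratic term provides damping. For $y\le4$ and $z\ge8$,
\begin{equation*}
2\sqrt z\,J^-[\Phi]=\tfrac23(z-4)^3-(z-y)(z-4)^2\le-\tfrac13(z-4)^3\le-\tfrac1{24}z^3 .
\end{equation*}
We have $F([0,4])\ge3/4$ and $\int_{x<8}x^{5/2}\dd F<32$. Jensen's inequality for the probability measure $x\,\dd F$ gives $\av{x^{5/2}}\ge M^{3/2}$. With Eq.~\eqref{eq:Jbound}, it follows that
\begin{equation*}
\iint J[\Phi]\,\dd F\,\dd F\le4\sqrt M+1-\tfrac1{32}M^{3/2}\le C-\tfrac1{64}Y^{3/2}.
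\end{equation*}
Using $Y^{3/2}\ge t_*^{1/4}Y-t_*^{3/4}$ and $q=t_*^{-5/4}$, we arrive at
\begin{equation}
\dot Y\le D+\frac{C}{\sqrt{t_*}}-\frac{Y}{64\,t_*},
\label{eq:Y}
\end{equation}
where the last two terms are absent for $q=0$. For $1\le t\le t_*$, Eqs.~\eqref{eq:D} and \eqref{eq:Y} give $Y(t)\le Y(0)+C\sqrt t$. For $t>t_*$, we use an integrating factor and apply Eq.~\eqref{eq:D} on consecutive intervals of length $t_*$. This gives $Y(t)\le Y(0)+C\sqrt{t_*}\sum_{j\ge0}e^{-j/64}$. Thus $M(t)\le M_0+CL(t)$ for all $t\ge1$, which completes the proof of Theorem 1.

\vspace{3mm}
\textbf{Moments and exponents.}
In the scaling window, Eq.~\eqref{eq:main} gives $M\asymp\sqrt t$ and $\nu\asymp1/\sqrt t$. By H\"older's inequality, $\av{x^p}\le\nu^{1-p}$ for $0<p\le1$ and $\av{x^p}\le M^{p-1}$ for $1\le p\le2$. The matching lower bounds follow from $1\le\av{x^p}\av{x^{2-p}}$ for $0<p<2$. This proves Eq.~\eqref{eq:laws}.

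The energy outside the band $\eta\sqrt t\le x\le\sqrt t/\eta$ is at most $\eta\sqrt t\,\nu+\eta M/\sqrt t\le C\eta$. Fix $\eta$ so that this is less than $1/4$. On any range that carries at least half of the energy, every median of the energy distribution then lies in the band. Put $\Lambda=t/t_0$. Equation~\eqref{eq:scaling} multiplies medians of $x$ by $\Lambda^{-2\beta}$, so $|2\beta+\frac12|\ln\Lambda\le2\ln(1/\eta)$. It multiplies the energy in the range by $\Lambda^{\alpha-5\beta}$, so $|\alpha-5\beta|\ln\Lambda\le\ln2$. These two bounds give Eq.~\eqref{eq:exponents}.

\vspace{3mm}
\textbf{Sharpness of the onset time.}
Let $q>0$ and let all atoms start at $x=1$. The variance $V=M-1$ then starts from zero. Equation~\eqref{eq:weak} applies to $x^2$, since $x^2-\Phi$ is a test function. If $v\ge1/2$, then $K[x^2]\le C(w-u)^2\le C[(w-1)^2+(u-1)^2]$. If $v<1/2$, Eq.~\eqref{eq:Kbound} gives $K[x^2]\le1/3\le\frac43(v-1)^2$. With Eq.~\eqref{eq:Jbound}, we get $\dot V\le C(V+q)$, and so $1-\nu\le V\le qe^{Ct}$. Condensing half of the atoms therefore takes a time of at least $c\ln(1/q)$. The matching upper bound is $s_0\le C\ell$.

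\vspace{3mm}
\textbf{Proof of Theorem 2.}
The functions $\Phi_R$, and $\chi(\cdot/r)$ for $r\ge1/4$, are affine on $[0,1/8]$. Equations~\eqref{eq:amp}--\eqref{eq:seed} thus remain valid for $r\ge1/4$, and the proof of the upper bound on $M$ is unchanged.

For the lower bound, let $I=[1,t]$ and $R=\eta\sqrt t$, where $\eta$ is a small numerical constant. We take the constant in $t\ge C\ell'$ large, depending on $\eta$, so that $2\le R\le\sqrt{|I|}$. For $r=\frac14,\frac12,1$, Eqs.~\eqref{eq:budget} and \eqref{eq:seed} give $\|S_r\|_I\le C\sqrt{\ell'}$. The energy in $[1/4,R)$ is at most $\sum_r2rS_r$, summed over dyadic $r\in[1/4,R]$. By Eq.~\eqref{eq:shell}, its norm on $I$ is at most $C(\sqrt{\ell'}+R)$. At some time $t'\in I$ this energy is therefore at most $C(\sqrt{\ell'/t}+\eta)\le1/4$. The atoms below $x=1/4$ hold at most another quarter, so at time $t'$ at least half of the energy lies at $x\ge R$.

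To carry this forward to time $t$, consider $\zeta(x)=x-\frac34R\,[1-\chi(x/R)]$. It vanishes on $[0,R/2]$, satisfies $0\le\zeta\le2x^2/R$, and is at least $x/4$ for $x\ge R$. Hence $\av\zeta\ge1/8$ at time $t'$. By Eq.~\eqref{eq:amp}, $\dd\av\zeta/\dd t=\frac34R\dot P_R\ge-2q\sqrt R$. The loss up to time $t\le t_*$ is thus at most $2qt\sqrt R\le2\sqrt\eta\le1/16$. We conclude that $M(t)\ge R\av\zeta/2\ge\eta\sqrt t/32$.

\vspace{3mm}
\textbf{Proof of Theorem 3.}
Use Eq.~\eqref{eq:weak} with $\varphi(x)=\lambda\psi(x/\lambda)$, for which $\av\varphi=\int\psi\,\dd G_s$ and $K[\varphi](\lambda u,\lambda v,\lambda w)=K[\psi](u,v,w)$. Split each factor $F$ into its condensed and non-condensed parts. Since $K$ vanishes when two of its arguments do,
\begin{equation*}
\frac{\dd}{\dd s}\int\psi\,\dd G_s=3(1-\nu)\iint K[\psi](0,\cdot,\cdot)\,\dd G_s\,\dd G_s
+\frac1\lambda\iiint K[\psi]\,\dd G_s\,\dd G_s\,\dd G_s
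+q\lambda^2\iint J[\varphi]\,\dd F\,\dd F .
\end{equation*}
By Eq.~\eqref{eq:K}, $3K[\psi](0,\cdot,\cdot)$ is the kernel in Eq.~\eqref{eq:three}. The two brackets in Eq.~\eqref{eq:K} are bounded in magnitude by $2\|\psi'\|_\infty(v-u)$ and, when the second is present, by $2\|\psi'\|_\infty u$. Hence $|K[\psi]|\le\|\psi'\|_\infty$. By Theorem 1, the total mass of $G_s$ is $\lambda\nu\le C/\sqrt s$. The term proportional to $\nu$ and the triple integral therefore contribute at most $C\|\psi'\|_\infty\lambda^{-1}s^{-3/2}$. Finally, $|J[\varphi]|\le4\lambda\|\psi\|_\infty\sqrt z$ and $\av{\sqrt x}\le\sqrt\nu$, so the last term is at most $Cq\lambda^3\|\psi\|_\infty\sqrt\nu\le C\|\psi\|_\infty\,q\lambda^{5/2}s^{-1/4}$ in magnitude.

\end{document}
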